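\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Fixpoint Theory Without a Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Non-expansiveness in the supremum norm is the usual hypothesis for bounding
least fixpoints from below, and under this hypothesis approximate fixpoints
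can now be found in polynomial time. We show that the norm is not needed.
Suppose that a function on $[0,1]^n$, given as a black box, maps every member
of a shrinking family of boxes into itself with margin $\eps$, and that the
corners of the boxes move along polygonal paths with $L$ segments. Knowing
only $L$ and $\eps$, we find a point of the smallest box in time polynomial
in $n$, $L$ and $\log(1/\eps)$. This extends the recent polynomial algorithm
for $\ell_\infty$-contractions to functions that contract in an unknown
weighted norm, or in no norm at all. As the main application we classify all
extensions of the standard toolbox (constants, minimum, maximum, average) by
finitely many monotone piecewise linear operations. Least fixpoints can be
computed exactly in polynomial time if the operations admit a common concave
gauge, and their threshold problem is NP-complete otherwise.
\end{abstract}

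\maketitle

\section{Introduction}

For a monotone function $f$ on a complete lattice, the Knaster--Tarski
theorem~\cite{Tar55} turns a pre-fixpoint into an upper bound for the least
fixpoint $\mu f$, and a post-fixpoint into a lower bound for the greatest
fixpoint $\nu f$. The two opposite bounds are harder to obtain. Baldan,
Eggert, K\"onig and Padoan~\cite{BEKP23} gave proof rules for them when $f$
is non-expansive in the supremum norm, and a related minimality test is due
to Adj\'e, Gaubert and Goubault~\cite{AGG14}. The functions
of~\cite{BEKP23} are assembled from a small toolbox, which suffices for
termination probabilities, behavioural metrics and simple stochastic games.
The technique rests on a Galois connection that adds a constant to the
values, and the authors ask whether other connections, such as multiplicative
ones, would bring further functions within reach.

Much has since been learnt about algorithms. Fixpoints of
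$\ell_\infty$-contractions can be approximated with polynomially many
queries~\cite{CLY24} and in quasi-polynomial time~\cite{SF26}. They can even
be approximated in polynomial time, by a method of OpenAI~\cite{Ope26}, which
we know through Fearnley's exposition~\cite{Fea26}. These algorithms use the
norm explicitly. Some hypothesis is certainly needed: for arbitrary monotone
functions the least fixpoint is NP-hard to compute~\cite{EPRY20}, and finding
any fixpoint is hard under cryptographic assumptions~\cite{BFHS26}.

We replace the norm by the mere existence of a short proof. The following
rules are sound for every monotone $f$ on $[0,1]^n$. Here $p$ and $q$ are
polygonal paths with $L$ segments, $\eps>0$, and the arguments of $f$ are
clipped to the cube.
\[
\frac{p(0)\le0\qquad\forall t.\ p(t)+\eps\le f(p(t))}{p(L)\le\mu f}
\qquad\qquad
\frac{q(0)\ge1\qquad\forall t.\ f(q(t))\le q(t)-\eps}{\nu f\le q(L)}
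\]
Two such paths trace the corners of a shrinking family of boxes that $f$ maps
into themselves. We call this family an \emph{$(L,\eps)$-funnel} and its last
box the \emph{tip}. The notion makes sense without monotonicity
(Definition~\ref{de:funnel}). It is a polygonal version of Bertsekas' box
condition for asynchronous iterations~\cite{Ber83}. Our main result is that
one can reach the tip without being shown the funnel.

\begin{theorem}[reaching the tip]\label{th:main}
There is a deterministic algorithm with the following property. Given $L$,
$\eps$ and an oracle for a function $f:[0,1]^n\to[0,1]^n$ that has an
$(L,\eps)$-funnel, it returns a point of $[0,1]^n$ in the tip of that funnel,
in time polynomial in $n$, $L$ and $\log(1/\eps)$.
\end{theorem}

A contraction in the supremum norm has a funnel with one segment, formed by
the balls around its fixpoint. So Theorem~\ref{th:main} contains the
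polynomial algorithm for contractions.

The theorem also tells us exactly how far the toolbox can be enlarged. Let
$\F$ be a finite set of monotone, continuous, rational piecewise linear
operations on $[0,1]$, to be used along with constants, minima, maxima and
averages. A \emph{gauge} for $\F$ is a non-zero continuous concave function
$v:[0,1]\to[0,\infty)$ such that
\[
\sum\nolimits_i\partial_ig(x)\,v(x_i)\le v(g(x))
\]
on all linear pieces of all $g\in\F$. The gauge $v=1$ expresses
non-expansiveness, and $v(x)=x$ expresses its multiplicative variant.

\begin{theorem}[dichotomy]\label{th:dichotomy}\leavevmode
\begin{enumerate}
\item If $\F$ has a gauge, then the least fixpoint of any function built from
the toolbox and $\F$ can be computed exactly in polynomial time.
\item If $\F$ has no gauge, then deciding whether $(\mu f)_1\le c$, for such
a function $f$ and a rational $c$, is NP-complete.
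\end{enumerate}
\end{theorem}

For an explicit gauge such as $1$ or $x$, part~(1) can be derived from the
contraction algorithm by a change of coordinates. In general the gauge comes
from a non-constructive argument, and we know of no way to evaluate it. Our
algorithm never does so.

\subsection*{Motivating example}
Let $\mathcal V$ be the value operator of a discounted stochastic game, a
contraction of $[0,1]^n$. Suppose that each state $i$ reports its value on a
private scale, an increasing polygonal bijection $\Phi_i$ of $[0,1]$ that we
are not told. What we observe is $f=\Phi^{-1}\circ\mathcal V\circ\Phi$. This
function is monotone, but it may be expansive in every norm, so neither the
rules of~\cite{BEKP23} nor the contraction algorithm apply to it. However,
$\Phi^{-1}$ turns the balls around the value of the game into boxes, and $f$
maps these into themselves. A corner changes direction only when one of its
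coordinates passes a breakpoint of its scale. Theorem~\ref{th:main} therefore
approximates the fixpoint of $f$ in time polynomial in the number of
breakpoints and in the bit-lengths of the slopes, the discount factor and the
precision.

\subsection*{Contributions}
We first convert a funnel into an unknown convex level function
(Section~\ref{se:funnels}). To minimise it we use a recursive betting market
(Section~\ref{se:search}). The architecture of this market is taken
from~\cite{Ope26,Fea26}: bettors with constantly many bets, thresholds set by
pivots, light and heavy rounds, a boosted hidden distribution, and medians.
That market chooses its next point by minimising a convex potential. This
step fails in our setting, because our bettors also have to guess slopes, and
the potential would weigh each bet by its slope. We replace it by an
equilibrium computation that needs no potential (Section~\ref{se:balanced}).
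Since the earlier result cannot be used as a black box, we prove everything
in full. Section~\ref{se:applications} gives two direct applications.
Section~\ref{se:toolboxes} proves Theorem~\ref{th:dichotomy}, where the main
step is to show that the flow of any gauge can be straightened into
polynomially many segments. All our polynomials have very large degree, and
we make no claim of practicality.

\section{Funnels and proof rules}\label{se:funnels}

Vectors are ordered componentwise, and a scalar is identified with a constant
vector. We write $\clip(x)$ for the point of $[0,1]^n$ nearest to $x$. Signs
and medians are taken componentwise. If an affine function of a single
coordinate is at most $t$ at more than half of an odd number of points, then
it is at most $t$ at their median. An oracle for $f$ returns $f(x)$, for
rational $x$, to any requested number of bits.

We use three standard facts \cite{Sch86,Ede87}.
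\begin{itemize}
\item A solvable system of strict and non-strict rational linear inequalities
has a solution of polynomial bit-length, and vertices of rational polytopes
have polynomial bit-length.
\item A rational with denominator at most $\Delta$ can be recovered in
polynomial time from an approximation with error below $1/(2\Delta^2)$.
\item In fixed dimension, the cells into which rational hyperplanes cut a
box can be computed in polynomial time, together with their volumes.
\end{itemize}

\begin{definition}[funnel]\label{de:funnel}
Let $f:[0,1]^n\to[0,1]^n$ and $0<\eps\le1$. Let $p,q:[0,L]\to[-1,2]^n$ be
affine on each interval $[j-1,j]$, with $p$ non-decreasing, $q$
non-increasing, $p(0)\le0$ and $q(0)\ge1$. They form an
\emph{$(L,\eps)$-funnel} if, for all $t$ and all $x\in[0,1]^n$,
\[
p(t)\le x\le q(t)\quad\text{implies}\quad p(t)+\eps\le f(x)\le q(t)-\eps .
\]
The \emph{tip} is the box $[p(L),q(L)]$. We call $p$ an
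\emph{$\eps$-ascent} if $f(\clip p(t))\ge p(t)+\eps$ for all $t$, and $q$ an
\emph{$\eps$-descent} if $f(\clip q(t))\le q(t)-\eps$ for all $t$.
\end{definition}

\begin{proposition}[proof rules]\label{pr:rules}
Let $f$ be monotone, let $p$ be an $\eps$-ascent and let $q$ be an
$\eps$-descent. Then $p(L)\le\mu f$ and $\nu f\le q(L)$, and $p,q$ form a
funnel.
\end{proposition}

\begin{proof}
If $x\in[0,1]^n$ and $x\ge p(t)$, then $x\ge\clip p(t)$ and hence
$f(x)\ge p(t)+\eps$. Together with its dual, this is the funnel condition.
Applied to $x=\mu f$, it shows that the largest $t$ with $p(t)\le\mu f$ is
$L$. The claim about $\nu f$ is dual.
\end{proof}

Paths with fewer than $L$ segments can be padded with constant ones. For the
algorithm it is convenient to describe a funnel by a Lyapunov function of the
max-separable kind studied in~\cite{DIRR15}.

\begin{definition}[level function]
An \emph{$(m,K,\eps)$-level function} for $f$, where $K\ge1\ge\eps>0$, is a
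function $T=\max(s_1,\dots,s_m)$ with two properties. Each \emph{score} $s_u$
is an affine function of a single coordinate, with coefficients at most $K$
in absolute value. Moreover,
\[
T(f(x))\le\max(T(x),0)-\eps\qquad\text{for all }x\in[0,1]^n .
\]
\end{definition}

\begin{theorem}[search with an unknown level function]\label{th:search}
Given $m,K,\eps$ and an oracle for a function that has an $(m,K,\eps)$-level
function $T$, one can find $x\in[0,1]^n$ with $T(x)\le0$ in time polynomial
in $n$, $m$ and $\log(K/\eps)$.
\end{theorem}

The time at which a point leaves a funnel need not be a convex function of
that point. It becomes convex when time is measured on a suitable
exponential scale.

\begin{proof}[Proof of Theorem~\ref{th:main} from Theorem~\ref{th:search}]
Put $\tilde p(t)=p(t)+\eps t/(2L)$ and $\tilde q(t)=q(t)-\eps t/(2L)$. Each
component now moves at a speed between $\eps/(2L)$ and $4$. Let
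$\kappa=8L/\eps$, and let $\psi$ be the continuous function on $[0,L]$ with
$\psi(L)=0$ and slope $-\kappa^{L-j}$ on $[j-1,j]$.

Consider the piecewise linear function $\tilde p_i(t)\mapsto\psi(t)$. On its
$j$-th piece the slope is negative, with absolute value between
$\kappa^{L-j}/4$ and $\kappa^{L-j+1}/4$. So the function is convex, and it is
the maximum of its $L$ affine pieces. Symmetrically,
$\tilde q_i(t)\mapsto\psi(t)$ is increasing and convex. Let $T$ be the
maximum of these $2nL$ affine functions. Their coefficients are at most
$K=(L+3)\kappa^L$, and
\[
T(x)\le\psi(t)\iff\tilde p(t)\le x\le\tilde q(t).
\]
For $x\in[0,1]^n$ we have $T(x)\le\psi(0)$, so we can choose $t$ with
$\psi(t)=\max(T(x),0)$. The funnel condition gives
$\tilde p(t)+\eps/2\le f(x)\le\tilde q(t)-\eps/2$. All slopes are at least
$1/4$ in absolute value, so $T(f(x))\le\psi(t)-\eps/8$. Hence $T$ is a
$(2nL,K,\eps/8)$-level function, and every point with $T\le0$ lies in the
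tip.
\end{proof}

\section{Balanced points}\label{se:balanced}

In this section $\|\cdot\|$ is the $\ell_1$-norm. Call $F:\R^n\to\R^n$
\emph{dissipative} if
\[
\langle F(x)-F(z),\sgn(z-x)\rangle\ge0
\]
whenever $x$ and $z$ differ in every coordinate. The next lemma combines
probabilistic bisection~\cite{Hor63} with the idea of recursive
regularisation~\cite{All18}. What matters is the logarithmic dependence on
the Lipschitz constant.

\begin{lemma}[balanced points]\label{le:balanced}
Let $e:\R^n\to[-1,1]^n$ be dissipative and $\Lambda$-Lipschitz, and let
$0<\delta<1$. Given an oracle for $e$, one can find a rational
$x\in[-2,3]^n$ such that
\[
\langle e(x),\sgn(y-x)\rangle\le\delta\qquad\text{for all }y\in[0,1]^n .
\]
The running time, and hence the bit-length of $x$, is polynomial in $n$,
$1/\delta$ and $\log\Lambda$.
\end{lemma}

\begin{proof}
Put $F_0(x)=e(x)+\clip(x)-x$. This function is dissipative and
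$(\Lambda+1)$-Lipschitz. For $y\in[0,1]^n$ we have
$\langle\clip(x)-x,\sgn(y-x)\rangle\ge0$. So it suffices to find $x$ with
$\|F_0(x)\|\le\delta$, which also forces $x\in[-2,3]^n$.

\emph{Regularisation.} Let $r_l=4n2^{-l}$, let $S\ge1$ be least with
$(\Lambda+1)r_{S+1}\le\delta/2$, and let $\gamma=\delta/(6S)$. We construct
centres $c_1=0,c_2,\dots,c_{S+1}$ and put
\[
F_l(x)=F_{l-1}(x)+\gamma(c_l-x)/r_l .
\]
Each $F_l$ is a bounded continuous function minus a positive multiple of the
identity. By Brouwer's theorem it has a zero $z_l$, and $\|z_0\|\le2n=r_1$.
For $l\ge1$, and $x,z$ that differ in every coordinate,
\begin{equation}\label{eq:strong}
\langle F_l(x)-F_l(z),\sgn(z-x)\rangle\ge\gamma\|x-z\|/r_l .
\end{equation}
By continuity, $\|F_l(x)-F_l(z)\|\ge\gamma\|x-z\|/r_l$ for all $x,z$.

We will ensure that $\|c_l-z_{l-1}\|\le r_l$ for every $l$. Suppose that this
holds up to $l$. Then $\|F_l(z_{l-1})\|\le\gamma$, so
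$\|z_l-z_{l-1}\|\le r_l$. Consequently
\[
\|z_l-c_l\|\le2r_l,\qquad\|z_l-c_h\|\le3r_h\quad(h\le l).
\]
At the end we obtain $\|F_0(z_S)\|\le3\gamma S=\delta/2$, and $x=c_{S+1}$ is
the required point.

\emph{Bisection.} It remains to find $c_{l+1}$ within $r_l/2$ of $z_l$. We
work in the box $c_l+[-3r_l,3r_l]^n$. On this box the estimates above bound
every component of $F_l$ by $19n$. Put $B=20n$ and $\eta=\gamma/(16nB^2)$.

For each $i$ we keep a probability density on the $i$-th side of the box,
initially uniform. In step $j=1,\dots,J$ let $x^j_i$ be its median. Let $g^j$
be a rounding of $F_l(x^j)$ with $\|g^j-F_l(x^j)\|\le\gamma/16$, and multiply
the $i$-th density at $\zeta$ by $1+\eta g^j_i\sgn(\zeta-x^j_i)$. The total
mass remains $1$.

Let $z$ be uniformly distributed in $z_l+[-\rho,\rho]^n$. Here $\rho\le r_l$
is so small that $\|F_l(z)\|\le\gamma/16$, and we can take $\log(r_l/\rho)$
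to be polynomial. The mean of the final $i$-th density at $z_i$ is at most
$1/(2\rho)$. Jensen's inequality therefore gives
\[
\mathbb E\sum_j\ln\bigl(1+\eta g^j_i\sgn(z_i-x^j_i)\bigr)\le\ln(3r_l/\rho).
\]
We use $\ln(1+a)\ge a-a^2$ for $|a|\le1/2$ and sum over $i$. For a
polynomially large $J$ this yields
\[
\frac1J\sum_j\mathbb E\langle g^j,\sgn(z-x^j)\rangle
\le n\eta B^2+\frac{n\ln(3r_l/\rho)}{\eta J}\le\frac\gamma8 .
\]
By \eqref{eq:strong} and the convexity of the norm, the $j$-th expectation is
at least $\gamma\|x^j-z_l\|/r_l-\gamma/8$. So the average of the $x^j$ is
within $r_l/4$ of $z_l$. We round it, with error at most $r_l/4$, to obtain
$c_{l+1}$.

The densities are step functions with rational values of polynomial
bit-length. Each median solves a linear equation in these values and the
earlier medians. So the common denominator of the medians grows by
polynomially many bits per step, and the running time is polynomial.
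\end{proof}

\section{Searching with an unknown level function}\label{se:search}

We now prove Theorem~\ref{th:search}. After halving $\eps$ we may treat the
oracle's answers, taken with error at most $\eps/(2K)$ and clipped, as exact.
Write the unknown scores as $s_u(x)=\alpha_u-\sigma_u\beta_ux_{i_u}$, with
$\sigma_u=\pm1$ and $\beta_u\ge0$. Fix
\[
k=11,\qquad c=\tfrac1{1000},\qquad\rho=\tfrac\eps5,\qquad C=4^{k+2},\qquad
G=2C+6,
\]
and let $D$ be the least odd integer with $(8/7)^D>m$.

\subsection{Bettors}
A \emph{bet} is a tuple $b=(i,\sigma,\alpha,\beta)$ with $1\le i\le n$,
$\sigma=\pm1$, $|\alpha|\le K+1$ and $0\le\beta\le K+1$. It is a guess at one
of the scores, namely $s_b(x)=\alpha-\sigma\beta x_i$. A \emph{bettor} is a
tuple $(j,b_0,b_1,\dots,b_k)$, consisting of an index $j\in\{0,\dots,D\}$ and
$k+1$ bets. Let $w_0$ be the uniform probability measure on bettors.

A \emph{history} is a sequence $h=(x^1,\dots,x^d)$ of points. It assigns to
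each bettor a \emph{threshold}
\[
\tau=0\ \text{ if }j=0,\qquad\tau=s_{b_0}(x^j)\ \text{ if }1\le j\le d,
\qquad\tau=+\infty\ \text{ if }j>d .
\]
At a point $x$ the bettor \emph{plays} the bet $b_l$, for $1\le l\le k$, if
$s_{b_l}(x)$ strictly exceeds both $\tau$ and the scores of its other bets
among $b_1,\dots,b_k$. Given a second point $y$, its \emph{payoff} is
$\sigma\sgn(y_i-x_i)$ if it plays $(i,\sigma,\alpha,\beta)$ at $x$, and $0$
if it does not play.

Let $w$ be a measure on bettors, their \emph{wealth}. Let $e_i(x)$ be the
fraction of $w$ that plays on coordinate $i$ with sign $+1$, minus the
fraction that does so with sign $-1$. The mean payoff is then
$\langle e(x),\sgn(y-x)\rangle$.

\begin{lemma}[the market is dissipative]\label{le:market}
If $w$ has a density with values in $[2^{-N},2^N]$ with respect to $w_0$,
then $e$ is dissipative and $4^{N+5}$-Lipschitz in the $\ell_1$-norm.
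\end{lemma}

\begin{proof}
Let $x,z$ differ in every coordinate. Up to a null set, all bets have
$\beta>0$ and there are no ties at $x$ or $z$. For a fixed bettor, let $a(x)$
be $\sigma\sgn(z_i-x_i)$ for the bet it plays at $x$, and let $a(z)$ be the
same quantity for the bet it plays at $z$. Either value is $0$ if no bet is
played. It suffices to show $a(x)\ge a(z)$.

Suppose $a(z)=1$. The bet played at $z$ then has a larger score at $x$. So
the bettor plays some bet $b$ at $x$, and $s_b(x)$ exceeds the scores of
$b_1,\dots,b_k$ at $z$. In particular $s_b(x)>s_b(z)$, which means $a(x)=1$.
Symmetrically, $a(x)=-1$ implies $a(z)=-1$. Hence $e$ is dissipative.

Now move $x$ by $\zeta$. A bettor changes its play only if two of the $k+1$
numbers $\tau,s_{b_1}(x),\dots,s_{b_k}(x)$ are within $2(K+1)\zeta$ of each
other. For each of the $66$ pairs, this confines one parameter $\alpha$ to an
interval of relative length at most $2\zeta$. The normalised density is at
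most $4^N$, so $e$ changes by at most $2\cdot132\cdot4^N\zeta$.
\end{proof}

\subsection{The algorithm}
A call at depth $d<D$ performs $r_d$ rounds. We take $r_d=60G+1$ for $d>0$,
and $r_0$ is an odd integer just above $60(1+\ln\Gamma)$, where
\[
\Gamma=(D+1)\bigl(64n(K+1)^2/\rho^2\bigr)^{k+1}.
\]
The total number $N$ of rounds in the recursion is then polynomial. Each call
returns a point of the cube and a positive function on bettors, its
\emph{multiplier}.

\medskip
\noindent\textbf{Solve}$(h,w)$, where $h=(x^1,\dots,x^d)$:
\begin{enumerate}
\item If $d=D$, let $\bar x$ be the median of $h$. Return $f(\clip\bar x)$
and the multiplier $1$.
\item Otherwise perform $r_d$ rounds, each consisting of three steps.
\begin{enumerate}
\item Apply Lemma~\ref{le:balanced}, with $\delta=c$, to the function $e$
given by $h$ and $w$. Let $x$ be the result.
\item Let $(y,R')$ be the result of \textbf{Solve}$((h,x),w)$.
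\item Put $Q=(1-2c)(1+\text{payoff}/4)+cR'$, where the payoffs are those for
$h$, $x$ and $y$. Replace $w$ by $Qw$.
\end{enumerate}
\item Return the median of the $r_d$ points $y$ and the product $R$ of the
$r_d$ factors $Q$.
\end{enumerate}
The output is the point returned by \textbf{Solve}$((),w_0)$.
\medskip

No multiplier creates wealth. Indeed, if $\int R'\,dw\le\int dw$, then step~(a)
gives
\[
\int Q\,dw\le\bigl((1-2c)(1+c/4)+c\bigr)\int dw\le\int dw .
\]
So $\int R\,dw\le\int dw$ holds for every call, by induction, where $w$ is
the wealth that the call receives.

We have $1/2\le Q\le2\max(1,R')$. Hence all densities lie in $[2^{-N},2^N]$
and Lemma~\ref{le:market} applies. In particular, the bit-length of the
points $x$ has a polynomial bound that does not depend on earlier points.

The function $e$ can be evaluated exactly. There are $(D+1)(2n)^{k+1}$
choices for the discrete parameters of a bettor, and for each of them the
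real parameters range over a box in $\R^{24}$. All plays so far are
determined by the signs of $O(N)$ affine forms on this box. On each cell of
the resulting arrangement the density is a constant rational of polynomial
bit-length. So $e(x)$ is obtained from polynomially many volumes in fixed
dimension. Therefore the algorithm runs in polynomial time.

\subsection{Correctness}
We show that a call which misses its target greatly enriches those bettors
whose guesses are right. The following data are used in the proof only.

\begin{definition}[context]
A \emph{context} for a call with history $(x^1,\dots,x^d)$ is a triple
$(j,u,p)$, where $0\le j\le d$, $1\le u\le m$ and $p$ is a probability
distribution on $\{1,\dots,m\}$. Its \emph{target} is $t=0$ if $j=0$, and
$t=s_u(x^j)$ otherwise. We require $t\ge0$ and, for all $u'$,
\begin{equation}\label{eq:context}
p(u')\ge\frac1m\Bigl(\frac47\Bigr)^d\,4^{\#\{l\,:\,s_{u'}(x^l)>t+2\rho\}} .
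\end{equation}
The call \emph{succeeds} in this context if the point $y$ it returns
satisfies $T(y)\le t-3\rho$. Otherwise it \emph{fails}.
\end{definition}

\begin{lemma}[leaves succeed]\label{le:leaves}
A call at depth $D$ succeeds in every context.
\end{lemma}

\begin{proof}
Since $p(u')\le1$ and $(8/7)^D>m$, the count in \eqref{eq:context} is less
than $D/2$ for every $u'$. Hence $T(\bar x)\le t+2\rho$. Iterating $f$ shows
that some $x^\circ\in[0,1]^n$ has $T(x^\circ)\le0$. Each coordinate of
$\clip\bar x$ lies between the corresponding coordinates of $\bar x$ and
$x^\circ$, so $T(\clip\bar x)\le t+2\rho$ as well. Applying $f$ gives level at
most $t+2\rho-\eps=t-3\rho$.
\end{proof}

Let $\lambda_u$ be the uniform distribution on the bets
$(i_u,\sigma_u,\alpha,\beta)$ with $\alpha-\alpha_u$ and $\beta-\beta_u$ in
$[0,\rho/4]$. The score of such a bet is within $\rho$ of $s_u$ throughout
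$[-2,3]^n$. Put $\lambda_p=\sum_up(u)\lambda_u$, and let $[j]$ denote the
unit mass at $j$. To a context at depth $d$ we associate the measure
\[
P=\frac12\,[j]\otimes\lambda_u\otimes\lambda_p^{\otimes k}
+\sum_{l=d+1}^D2^{d-l-1}\,[l]\otimes\lambda_p^{\otimes(k+1)} .
\]
It has total mass at most $1$, and $P\le\Gamma w_0$. The bettors of the first
summand have thresholds within $\rho$ of $t$. The others do not play in the
rounds of this call.

\begin{lemma}[failure yields gain]\label{le:gain}
If a call at depth $d<D$ fails in a context, then its multiplier satisfies
$\int\ln R\,dP\ge r_d/60$.
\end{lemma}

\begin{proof}
We use downward induction on $d$. Consider one round, with point $x$ and with
child result $(y,R')$. We abbreviate $s_{u'}(x)$ to $s(u')$.

\emph{Contexts for the child.} Let $t'\ge t$ be such that
$A=\{s>t'+2\rho\}$ has $p(A)\le1/4$. Define
\[
p'=p\cdot(1+3\cdot\mathbf 1_A)/(1+3p(A)).
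\]
Then $p'\le4p$, and $p'$ satisfies \eqref{eq:context} for the child with
target $t'$.

Call the round \emph{light} if $p\{s>t+2\rho\}\le1/4$. In this case we give
the child the context $(j,u,p')$, with $t'=t$. Otherwise the round is
\emph{heavy}, and we consider the set $\Pi$ of \emph{pivots}, that is, of
those $u'$ with
\[
p\{s>s(u')\}<\tfrac14\qquad\text{and}\qquad p\{s\ge s(u')\}>\tfrac18 .
\]
The first condition excludes mass at most $3/4$ and the second at most $1/8$,
so $p(\Pi)\ge1/8$. Each pivot has $s(u')>t+2\rho$. It gives the child a
context $(d+1,u',p')$ with target $t'=s(u')$.

We distinguish three kinds of rounds. Note that a bet drawn from
$\lambda_{u'}$ has payoff $+1$ whenever it is played and $s(u')>T(y)$, since
then $s_{u'}(y)<s_{u'}(x)$.

\emph{(i) The round is light and the child succeeds.} Suppose that a bettor
of the first summand of $P$ plays a bet drawn from $\lambda_{u'}$. The score
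of this bet exceeds $t-\rho$, so $s(u')>t-2\rho>T(y)$. Hence no payoff is
negative, and
\[
\int\ln Q\,dP\ge\ln(1-2c)\ge-\tfrac1{400}.
\]

\emph{(ii) The round is heavy and the child succeeds for some pivot.} Let
$t'$ be the target of that pivot, and draw a bettor from the first summand.
With probability at least $1-(7/8)^{11}\ge3/4$, one of $b_1,\dots,b_k$ comes
from an index with $s\ge t'$. The largest score among these bets is then at
least $t'-\rho>t+\rho$, so almost surely the bettor plays. The bet played
comes from an index with $s\ge t'-2\rho>T(y)$, so its payoff is $+1$.
Therefore
\[
\int\ln Q\,dP\ge\tfrac12\bigl(\tfrac34\ln\tfrac54+\tfrac14\ln\tfrac34\bigr)
-\tfrac1{400}\ge\tfrac1{25}.
\]

\emph{(iii) The child fails in all the contexts we gave it.} By
Lemma~\ref{le:leaves} the child is not a leaf. By induction,
$\int\ln R'\,dP'\ge G$ for the measure $P'$ of each of these contexts. In a
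light round let $\bar P=P'$. In a heavy round let $\bar P$ be the average of
the measures $P'$ over a pivot drawn from $p$ conditioned on $\Pi$.

We claim that $\bar P\le CP$. The summands with $l\ge d+2$ grow by a factor
of at most $2\cdot4^{k+1}$. In a light round, the first summand grows by a
factor of at most $4^k$. In a heavy round, the first summand of $\bar P$ is
at most
\[
\tfrac12\cdot8\cdot4^k\,[d+1]\otimes\lambda_p^{\otimes(k+1)},
\]
which is $C$ times the summand $l=d+1$ of $P$. This proves the claim.

Since $Q\ge\max(1/2,cR')$, we have $1+\ln Q\ge\max(0,\ln R'-6)$. Hence
\[
\int(1+\ln Q)\,dP\ge\frac1C\int(1+\ln Q)\,d\bar P\ge\frac{G-6}C=2,
\]
and so $\int\ln Q\,dP\ge1$.

If more than half of the rounds were of kind~(i), then the median of their
points $y$ and the remaining ones would have level at most $t-3\rho$, and the
call would succeed. So at least half of the rounds are of kind (ii) or (iii),
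and
\[
\int\ln R\,dP\ge\frac{r_d}2\Bigl(\frac1{25}-\frac1{400}\Bigr)\ge\frac{r_d}{60}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:search}]
Give the outermost call the context with $j=0$ and $p$ uniform. Using
$\ln a\le a$ and $P\le\Gamma w_0$, we get
\[
\int\ln R\,dP\le\ln\Gamma+\int\frac R\Gamma\,dP\le\ln\Gamma+\int R\,dw_0
\le\ln\Gamma+1<\frac{r_0}{60}.
\]
By Lemma~\ref{le:gain} the call succeeds, so its output has level at most
$-3\rho$.
\end{proof}

\section{Applications}\label{se:applications}

\subsection{Contractions with unknown weights}
For $x^*\in[0,1]^n$ and weights $w^-,w^+\in[1/W,1]^n$ put
\[
d(x)=\max_i\max\bigl((x^*_i-x_i)/w^-_i,\ (x_i-x^*_i)/w^+_i\bigr).
\]

\begin{corollary}[unknown weights]\label{co:weights}
Suppose that $d(f(x))\le(1-\gamma)\,d(x)$ for all $x\in[0,1]^n$, where $x^*$
and the weights are unknown. Then $x^*$ can be approximated within
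$\eta\in(0,1)$ in time polynomial in $n$ and $\log(W/(\gamma\eta))$.
\end{corollary}

\begin{proof}
The function $d-\eta$ is a $(2n,W+1,\gamma\eta)$-level function.
\end{proof}

\subsection{Games with growth}
Let each component of $f:\R^n\to\R^n$ be either a maximum or a minimum of
finitely many terms $a\cdot x+b$, with rational $a\ge0$ and $b$. The entries
of $a$ may sum to more than $1$. A strategy for Max or Min selects one term
in each of that player's components, and a pair of strategies $\sigma,\tau$
determines a matrix $A_{\sigma\tau}$. A strategy is \emph{halting} if this
matrix has spectral radius below $1$ against every strategy of the opponent.
It is \emph{optimal} at a fixpoint if the terms it selects attain the maxima
or minima there.

\begin{corollary}[halting optimal strategies]
If $f$ has a fixpoint $x^*$ at which both players have halting optimal
strategies, then $x^*$ can be computed exactly in polynomial time.
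\end{corollary}

Nothing is assumed about the other strategies, so $f$ need not be
non-expansive in any norm.

\begin{proof}
Let $\sigma$ be the strategy of Max. Among the vectors
$(I-A_{\sigma\tau})^{-1}1$, let $w^-$ have the largest sum of entries. Then
$1+A_{\sigma\tau}w^-\le w^-$ for all $\tau$, since otherwise changing one row
would give a larger vector. So for $t\ge0$, the inequality $x\ge x^*-tw^-$
implies $f(x)\ge x^*-t(w^--1)$. The strategy of Min gives a vector $w^+$ with
the dual property.

The vectors $x^*$, $w^-$ and $w^+$ solve non-singular linear systems, so they
have polynomial bit-length. Hence $f$ contracts the corresponding function
$d$ by a factor $1-\gamma$, with $\log(1/\gamma)$ polynomial. Clip $f$ to a
box that is known to contain $x^*$, rescale, apply
Corollary~\ref{co:weights}, and round.
\end{proof}

\section{Classifying toolboxes}\label{se:toolboxes}

\subsection{Operations and gauges}

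\begin{definition}[operation, system]
An \emph{operation} is a monotone continuous function $g:[0,1]^k\to[0,1]$
whose domain is a finite union of full-dimensional rational polytopes, its
\emph{pieces}, on each of which $g(x)=a\cdot x+b$ with rational $a,b$. Fix a
finite set $\F$ of operations. A \emph{gate} is a rational constant, a binary
minimum or maximum, an average $\lambda x+(1-\lambda)y$ with rational
$\lambda\in[0,1]$, or a member of $\F$. An \emph{$\F$-system} is a function
$f:[0,1]^n\to[0,1]^n$ each of whose components is one gate applied to
variables. Numbers are written in binary.
\end{definition}

A function given by an acyclic circuit of gates becomes a system if we add
one variable per gate. This does not change the least fixpoint on the
original variables. For $\F=\emptyset$ we obtain the toolbox
of~\cite{BEKP23} over $[0,1]$, with rational data.

\begin{definition}[gauge]
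A \emph{gauge} for $\F$ is a non-zero continuous concave function
$v:[0,1]\to[0,\infty)$ such that, for every $g\in\F$, every piece of $g$ with
slope $a$, and every $x$ in this piece,
\begin{equation}\label{eq:gauge}
\sum\nolimits_ia_iv(x_i)\le v(g(x)).
\end{equation}
\end{definition}

By concavity, $v$ is positive on $(0,1)$ and the basic gates also satisfy
\eqref{eq:gauge}. We use \eqref{eq:gauge} mainly as a speed limit. If $x(t)$
is a Lipschitz path with $|x_i'|\le v(x_i)$ for all $i$, then $y=g(x(t))$
satisfies
\begin{equation}\label{eq:speed}
|y'|\le v(y)\quad\text{almost everywhere.}
\end{equation}
Indeed, where both derivatives exist we have $y'=a\cdot x'$ for some piece
containing $x(t)$. Thus moving values along $x'=v(x)$ takes over the role
that adding a constant has in~\cite{BEKP23}.

\begin{example}
The gauge $1$ fits exactly the non-expansive operations. The MV-sum
$x\oplus y=\min(1,x+y)$ has the gauge $x$, whose flow is multiplicative. Its
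dual $x\otimes y=\max(0,x+y-1)$ has the gauge $1-x$. The two operations
$\min(2x,\frac12)$ and $\max(2x-1,\frac12)$ share the gauge $\min(x,1-x)$.
The set $\{\oplus,\otimes\}$ has no gauge: $\oplus$ forces
$2v(\frac12)\le v(1)$, and $\otimes$ forces $v(1)=0$.
\end{example}

The next construction resembles that of extremal norms~\cite{RS60}.

\begin{lemma}[gauge or repelling point]\label{le:alternative}
If $\F$ has no gauge, then there are a unary circuit $h$ and rationals $x_0$,
$r>0$ and $s>1$ such that $h(x)=x_0+s(x-x_0)$ on
$[x_0-r,x_0+r]\subseteq(0,1)$.
\end{lemma}

\begin{proof}
For rational $y\in[0,1]$, let $W(y)$ be the supremum of all $w$ such that
some unary circuit $h$ satisfies $h(\frac12+t)=y+wt$ for all small $t\ge0$.
Constants give $W\ge0$, the identity gives $W(\frac12)\ge1$, and averages
show that $W$ is concave on the rationals.

Suppose that $W(\frac12)=1$. Then $W\le2$ by concavity, so $W$ extends from
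the rationals of $(0,1)$ to a continuous concave function $v$ on $[0,1]$.
Take a rational $x$ in the interior of a piece with slope $a\ne0$. Then
$g(x)\in(0,1)$, and substituting circuits into $g$ gives
$\sum_ia_iW(x_i)\le W(g(x))$. By continuity $v$ is a gauge, contrary to the
hypothesis.

So some circuit $h_0$ fixes $\frac12$ and has slope $s_0>1$ on an interval to
the right of $\frac12$. Take $h=\lambda h_0+(1-\lambda)c$, where
$1/s_0<\lambda<1$ and $c$ is slightly below $\frac12$. This circuit has a
fixpoint inside that interval, with slope $\lambda s_0>1$.
\end{proof}

\subsection{Toolboxes without a gauge}
This is the easier half of the dichotomy. As in~\cite{EPRY20}, a
one-dimensional iteration scans all truth assignments. To do this with
monotone gates we use a real-valued form of Berkowitz's elimination of
negations~\cite{Ber82}.

\begin{proof}[Proof of Theorem~\ref{th:dichotomy}(2)]
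We have $(\mu f)_1\le c$ if and only if some $x$ satisfies $f(x)\le x$ and
$x_1\le c$. Once a piece has been guessed for each gate, this is a linear
program. So the problem is in NP.

Take $h,x_0,r,s$ from Lemma~\ref{le:alternative} and put
$\kappa=r(s-1)/(2s)$. Let $|\alpha|,|\beta|\le\kappa$ and
$\lambda=(1+\alpha)/s$. Then $0<\lambda<1$ and $|\beta|/(1-\lambda)\le r$,
and for $|x-x_0|\le r$ we have
\[
x+\alpha(x-x_0)+\beta
=\lambda h(x)+(1-\lambda)\bigl(x_0+\tfrac\beta{1-\lambda}\bigr).
\]
Given a CNF formula with $M$ variables, put $B=2^M$ and use the coordinate
$t\in[0,2B]$ defined by $x=x_0+\kappa t/(2B)$. Minima, maxima and averages
commute with this change of coordinate. By the last display we can also
compute $t+\alpha t$ and $t+\alpha$ for $|\alpha|\le\kappa$.

Let $g_1,\dots,g_J$ be the nodes, in topological order, of any circuit built
from $t$, $1$, addition, negation and maximum. We compute the two functions
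$t\pm\kappa2^{-j}g_j(t)$ by induction on $j$. Averaging with $t$ lets us
reduce the factor in front of $g_j$ at will. The nodes $t$ and $1$ have been
dealt with, and negation exchanges the two functions. For a sum, reduce both
arguments to the factor $\kappa2^{-(j-1)}$ and average them. For a maximum,
reduce both arguments to the factor $\kappa2^{-j}$, and take the maximum of
the plus versions and the minimum of the minus versions.

Now put $t_M=t$ and, for $i=M-1,\dots,0$,
\[
b_i=\max(0,\min(1,t_{i+1}-2^i+1)),\qquad t_i=t_{i+1}-2^ib_i .
\]
The $b_i$ always lie in $[0,1]$, and for an integer $t\in[0,B)$ they are its
binary digits. Let $\Psi(t)$ be the value of the formula on the $b_i$,
computed with $\min$, $\max$ and $1-b$. By the previous paragraph there is a
polynomial-size circuit of gates that computes, for some $\eta>0$ and all
$t\in[0,2B]$,
\[
f(t)=\max\bigl(0,\min\bigl(2B,\ t+\eta(3-4\Psi(t))\bigr)\bigr).
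\]
The outer maximum and minimum keep all values of $f$, and hence all its
fixpoints, in $[0,2B]$.

If the formula is unsatisfiable, then $\Psi\le\frac12$ everywhere, since
otherwise rounding the $b_i$ would satisfy it. In this case $\mu f=2B$. If
the formula is satisfiable, then $f(t)\le t$ for some integer $t<B$, and so
$\mu f<B$.
\end{proof}

\subsection{Straightening the flow}
Let $v$ be a gauge. By \eqref{eq:speed}, its flow leads downwards through
post-fixpoints and upwards through pre-fixpoints. These curves are not
polygonal, and a naive approximation with error $\eps$ needs a power of
$1/\eps$ many segments. The next lemma shows that far fewer chords suffice.
Fix $0<\theta,\eps<1/4$ and put $I=[\theta,1-\theta]$.

\begin{lemma}[straightening]\label{le:straight}
Let $g$ be an operation with gauge $v$, and let $X(t)=(x(t),Y(t))$ be a curve
with $Y(0)\le g(x(0))$. Assume that $Y$ stays in $I$ and satisfies
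$Y'=-v(Y)$. Assume that each $x_i$ is either constant, or starts in $I$ and
satisfies $x_i'=-v(x_i)$ until it stops at $\theta$.

Then $Y(t)\le g(x(t))$ for all $t$. Moreover, the curve can be cut into
$\log^{O(1)}(1/(\theta\eps))$ arcs such that every point $(x,Y)$ in the
convex hull of an arc satisfies $Y\le g(x)+\eps$. The implied constants
depend only on $g$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:speed}: if $\Phi'=1/v$, then
$\Phi(g(x(t)))-\Phi(Y(t))$ is non-decreasing while $g(x(t))\in(0,1)$.

Extend $g$ to $\R^k$ by clipping its argument. Let $\ell_a$, for
$a\in\mathcal A$, be the distinct affine functions of the extension. Put
$\kappa_a(x,Y)=\ell_a(x)-Y$, and let $G_a$ be the part of the graph of $g$
lying over the closed full-dimensional pieces on which $g=\ell_a$. Distances
are Euclidean.

\emph{Step 1: a differential inequality.} Concavity gives
\[
|v(\xi')-v(\xi)|\le|\xi'-\xi|\,v(\xi)/\min(\xi,1-\xi)
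\qquad(0<\xi<1,\ 0\le\xi'\le1).
\]
Apply \eqref{eq:gauge} at the point of $G_a$ nearest to $X(t)$, after
clipping it to the cube. Clipping does not increase the distance to $X(t)$,
and the slopes of the extension are at most those of the corresponding pieces
of $g$. We obtain, almost everywhere,
\begin{equation}\label{eq:diff}
(\kappa_a\circ X)'\ge-\omega(t)\dist(X(t),G_a).
\end{equation}
Here $\omega$ is a constant times the sum of $v(\xi)/\min(\xi,1-\xi)$ over
the coordinates $\xi$ that are moving at time $t$. These coordinates move
monotonically in $I$ with speed $v(\xi)$, so
$\int\omega\,dt=O(\log(1/\theta))$.

\emph{Step 2: faces.} Consider the non-empty sets $A\subseteq\mathcal A$ for
which $G_A=\bigcap_{a\in A}G_a$ is non-empty. Let $V_A\supseteq G_A$ be the
affine space on which all $\kappa_a$ with $a\in A$ vanish, and put
\[
D_A=\dist(\cdot,G_A),\qquad E_A=\min_{a\notin A}D_{A\cup\{a\}},\qquad
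\xi_A=\max_{a\in A}|\kappa_a|,
\]
where distances to the empty set are infinite. The distance to $V_A$ is a
norm of the vector $(\kappa_a)_{a\in A}$. So there is a constant $H\ge1$ such
that this norm and $\xi_A$ are within a factor $H$ of each other, for every
$A$.

Take a point of $G_A$ that lies in no $G_a$ with $a\notin A$. Near this point
$g$ uses only the functions $\ell_a$ with $a\in A$, so its graph is locally
invariant under translations parallel to $V_A$. The point is therefore
interior to $G_A$ relative to $V_A$. Considering nearest points, we conclude
that everywhere
\begin{equation}\label{eq:faces}
D_A\le E_A,\qquad\text{and}\qquad D_A=E_A\ \text{ or }\ D_A=\dist(\cdot,V_A).
\end{equation}

\emph{Step 3: calm arcs.} Call an arc with convex hull $Z$
\emph{$(A,c)$-calm} if $D_A$ and all $\kappa_a$ with $a\in A$ vary on $Z$ by
at most $c(\min_ZD_A+\eps)$. Subarcs inherit this property. We claim that,
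for every $A$ and every constant $c\in(0,1)$, the curve can be cut into
$\log^{O(1)}(1/(\theta\eps))$ arcs that are $(A,c)$-calm.

We use downward induction on $A$. First cut the curve into arcs that are
$(A\cup\{a\},c')$-calm for all $a\notin A$ with $G_{A\cup\{a\}}\ne\emptyset$,
where $c'=c/(2H+2)$. Consider one such arc, with convex hull $Z$.

Suppose that $D_A=E_A$ at some point of $Z$, and let $E=\min_ZE_A$. Apply
calmness to the set $A\cup\{a\}$ that attains this minimum. It shows that
$E_A$ and the $\kappa_a$ with $a\in A$ vary on $Z$ by at most $c'(E+\eps)$.
So $\dist(\cdot,V_A)$ varies by at most $Hc'(E+\eps)$. Since $Z$ is connected
and $D_A$ is continuous, \eqref{eq:faces} shows that $D_A$ varies by at most
$(H+1)c'(E+\eps)=\frac c2(E+\eps)$. As $D_A\ge E$ somewhere, we get
$\min_ZD_A+\eps\ge\frac12(E+\eps)$. Hence the arc is already $(A,c)$-calm.

Otherwise $D_A=\dist(\cdot,V_A)$ on all of $Z$. Write $\kappa_a$ and $\xi$
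for the values of $\kappa_a$ and $\xi_A$ along the arc. By \eqref{eq:diff},
$\kappa_a'\ge-H\omega\xi$ for all $a\in A$. Cut the arc into
$O(\log(1/\theta))$ parts with $H\int\omega\le\frac12$, and consider one
part. If $M$ is the maximum of $\xi$ on $[t_1,t_2]$, then on this interval
\[
\kappa_a(t_1)-M/2\le\kappa_a\le\kappa_a(t_2)+M/2 .
\]
Thus $M\le2\max(\xi(t_1),\xi(t_2))$. So for any $h>0$ we have $\xi\le2h$
between the first and the last time at which $\xi\le h$. During that period
each $\kappa_a$ has net change at most $2h$ and negative variation at most
$h$, hence total variation at most $4h$. Summing over $h=2^j\eps$ gives
\[
\int\frac{\sum_{a\in A}|\kappa_a'|}{\xi+\eps}\,dt=O(\log(1/\eps)).
\]
Cut the part into $O(\log(1/\eps))$ arcs on which this integral is at most a
small constant $c''$. On each of them, $\xi+\eps$ changes by a factor of at
most $e^{c''}$, and every $\kappa_a$ varies by $O(c'')(\min\xi+\eps)$. The
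$\kappa_a$ are affine, so the latter bound also holds on the convex hull.
There $D_A$ is a norm of $(\kappa_a)_{a\in A}$ comparable to $\xi_A$. So
these arcs are $(A,c)$-calm if $c''$ is small enough, and the claim follows.

\emph{Step 4: conclusion.} Cut the curve into arcs that are $(\{a\},c)$-calm
for all $a\in\mathcal A$. Suppose that the convex hull $Z$ of an arc contains
a point above the graph of $g$. The arc itself lies on or below the graph, so
$Z$ meets some $G_a$. Then $\min_ZD_{\{a\}}=0$, and all of $Z$ is within
$c\eps$ of the graph. Since $g$ is Lipschitz, this gives $Y\le g(x)+\eps$ on
$Z$ if $c$ is small enough.
\end{proof}

The symmetry $x\mapsto1-x$ gives the dual statement, for curves that move
upwards and stop at $1-\theta$. For constants and averages no cutting is
needed, since these gates are affine.

\subsection{Toolboxes with a gauge}

\begin{proof}[Proof of Theorem~\ref{th:dichotomy}(1)]
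Fix a gauge $v$. The polynomials below may depend on $\F$ and $v$. Let $f$ be
an $\F$-system and let $z=\mu f$.

For each gate choose a piece containing its arguments at $z$. The
pre-fixpoints that respect these pieces form a rational polytope with least
element $z$. So $z$ is a vertex, and its entries have denominators at most
$\Delta=2^{\mathrm{poly}}$. It suffices to approximate $z$ within
$\eta=1/(8\Delta^2)$.

\emph{Zero entries.} Suppose that $v(0)=0$. We claim that whether a gate $g$
vanishes at $x$ depends only on $A=\supp x$. If $g(x)=0$, then
$g(t\mathbf 1_A)=0$ for small $t>0$. If this function of $t$ had a last zero
$t_0<1$, then the ray would continue into a piece with $a_i>0$ for some
$i\in A$. By \eqref{eq:gauge} we would have $a_iv(t_0)\le v(0)=0$, which is
impossible. So $g(\mathbf 1_A)=0$, and the claim follows by monotonicity.

Since $z=\lim_jf^j(0)$, the claim gives $\supp z=\supp f^n(0)$. We compute
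this set and replace all other variables by the constant $0$. So in the case
$v(0)=0$ we may assume that $z\ge1/\Delta$.

\emph{A strict post-fixpoint.} As $\lambda$ increases to $1$, the points
$\mu(\lambda f)$ increase to a fixpoint of $f$ below $z$, and hence to $z$.
So there is a point $b$ with $z-\eta\le b\le z$ such that, for each $i$,
either $b_i=0$ or $f(b)_i>b_i$. Once the pieces and the zero entries are
fixed, these conditions are linear, so $b$ can be chosen of polynomial
bit-length. We can therefore fix $\theta=2^{-\mathrm{poly}}$, depending only
on the size of $f$, such that
\[
f(b)_i\ge b_i+2\theta\qquad\text{whenever }b_i>0 .
\]

\emph{A pre-fixpoint.} If $\theta$ is small enough, there is also a
pre-fixpoint $z^+\ge2\theta$ with $z\le z^+\le z+\eta$. If $v(0)=0$, take
$z^+=z$. If $v(0)>0$, start at $z$ and let every entry move along
$\xi'=v(\xi)$, stopping at $1$, for time $2\theta/\min_{[0,1/2]}v$. The
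result is at least $2\theta$ and at most $z+O(\theta)$. By \eqref{eq:speed}
it is a pre-fixpoint.

\emph{The funnel.} Put $\eps=\theta^2/4$ and define the monotone function
\[
\hat f(x)=\max\bigl(\theta+\eps,\ \min(1-\theta-\eps,\ f(x)-2\eps)\bigr).
\]
Start at $\max(b,\theta)$ and let every entry $\xi_i$ move along
$\xi_i'=-v(\xi_i)$ until it stops at $\theta$. For each $i$ with
$b_i>\theta$, let $Y_i$ follow the same equation from $b_i+\theta$, for as
long as $\xi_i$ is moving. The integral of $1/v$ from $\xi_i$ to $Y_i$ is
constant in time, and $v\ge\theta\max v$ on $I$. Hence
\[
Y_i-\xi_i\ge\theta^2=4\eps .
\]
Apply Lemma~\ref{le:straight} to the gate of each such $i$, with $Y=Y_i$.
Take the common refinement of all these cuts, and cut also at the times when
entries stop. Replacing arcs by chords, we obtain a polygonal path with
polynomially many segments.

Consider a point $x$ on one of the segments. If entry $i$ is moving on this
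segment, then $f(x)_i\ge x_i+3\eps$ and $x_i\le1-2\theta$, so
$\hat f(x)_i\ge x_i+\eps$. If entry $i$ is not moving, then $x_i=\theta$ and
the same inequality holds by the definition of $\hat f$. Reverse the path and
prefix it with the segment from $0$ to $\theta$. This gives an $\eps$-ascent
for $\hat f$ that ends at $\max(b,\theta)$.

Dually, move upwards from $\min(z^+,1-\theta)$ to $1-\theta$, and apply the
dual of Lemma~\ref{le:straight} with $Y=\xi_i$. On the chords, every moving
entry satisfies $f(x)_i\le x_i+\eps$ and $x_i\ge2\theta$. Hence
$\hat f(x)_i\le x_i-\eps$, and for entries at $1-\theta$ this holds by
definition. Reversing the path and prefixing it with the segment from $1$ to
$1-\theta$, we get an $\eps$-descent that ends at $\min(z^+,1-\theta)$.

By Proposition~\ref{pr:rules}, $\hat f$ has an $(L,\eps)$-funnel with
polynomial $L$, whose tip is contained in $[z-\eta,z+\eta]$. We run the
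algorithm of Theorem~\ref{th:main} on $\hat f$ and round its output to $z$.
Apart from the polynomial bounds, all that the algorithm needs to know about
$v$ is whether $v(0)=0$.
\end{proof}

\section{Conclusion}

The proof rules of~\cite{BEKP23} and the algorithms
of~\cite{CLY24,SF26,Ope26} rely on a metric that is fixed in advance. We have
seen that it is enough for a polygonal family of invariant boxes to exist,
and that the cost of reaching its tip is polynomial in the length of its
description. For piecewise linear toolboxes this reaches the boundary of
tractability. Unless $\mathrm P=\mathrm{NP}$, least fixpoints are efficiently
computable exactly when the additive connection of~\cite{BEKP23} can be
replaced by the flow of a concave gauge.

Several questions remain open. The degree of our polynomials is far too large
for practical use. Our algorithm needs both an ascent and a descent, and we
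do not know whether a short ascent alone allows one to find a post-fixpoint
above its end. We also do not know whether the existence of a gauge is
decidable, or whether a toolbox with a gauge always has one that can be
evaluated efficiently. Finally, it would be interesting to extend the
classification to nested fixpoints and to non-linear operations.

\end{document}
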